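\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage{natbib}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]

\newcommand{\R}{{\rm R}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\cl}{{\rm cl}}
\newcommand{\reals}{\mathbb R}

\begin{document}
\title{Finite Mechanisms for\\ Interim Correlated Rationalizability}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We characterize the social choice functions that a finite mechanism implements exactly in interim correlated rationalizable strategies. The characterization holds in every finite environment, without transfers and without restrictions on preferences, beliefs, or the number of agents. Two conditions are necessary and sufficient. Monotonicity requires that every deception unravel. Sharing, which is new, requires that the effect of any profile of lies be divisible among the liars so that each gains from retracting her own. When both hold, a finite mechanism makes the truthful report the only rationalizable message of every type. Both conditions reduce to finitely many systems of linear inequalities, so implementability is decidable. With generic private values over three or more outcomes, they amount to strict incentive compatibility and a form of interim rationalizable monotonicity. In every finite environment, the closure of the set of implementable functions is a polytope.
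\end{abstract}

\section{Introduction}\label{sec:intro}

Interim correlated rationalizability, or ICR, describes the behavior that is consistent with a given type space and common belief in rationality \citep{DFM}. A designer who is unwilling to select among such behaviors needs every rationalizable message profile to produce the intended outcome.

An ICR calculation has two inputs: an information structure and a game. \citet{GV} fix the game and let information vary. They replace the search over all common priors by obedience constraints on a countable domain. We fix the information and let the game vary over all finite mechanisms. The question is whether this search also admits an exact reduction.

The benchmark is the revelation principle. If one good equilibrium is enough, the search over mechanisms reduces to linear incentive constraints on the social choice function itself. For full implementation, the general results rely on infinite mechanisms. Following \citet{Maskin}, they remove unwanted behavior through integer games, in which no best response exists. \citet{Jackson} criticized this device and showed that it affects what can be implemented. For rationalizability and finite mechanisms, a characterization is known under complete information with quasi-linear transfers \citep{CKSX}. To our knowledge, none is available under incomplete information or for general preferences.

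Our main result gives a characterization for every finite environment. A social choice function is implementable by a finite mechanism if and only if it satisfies two conditions. \emph{Monotonicity} asks that any pattern of lies, or of types that the designer fails to tell apart, can be broken by a local change in outcomes. \emph{Sharing} concerns simultaneous lies. The difference between the intended outcome and the outcome of a false report profile must be a sum of shares, one for each liar, such that every liar expects her own share to be strictly beneficial. When only one agent lies, this is strict incentive compatibility.

Necessity comes from the ICR hierarchy of an implementing mechanism. We follow each false report through the rounds of elimination, replacing it by a dominating mixture whenever it is eliminated. An agent's share is the total change in outcome due to her own replacements. Thus a hierarchy of any length is summarized by finitely many vectors.

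For sufficiency, agents first acquire a small reason to signal that they lie, and small bets then identify the correct report. Lies are next withdrawn in small portions, and the agent who withdraws a portion receives exactly her share. The main difficulty is that types which cannot be told apart may need different shares. We run the withdrawal on many scales at once and test, at each scale, whether the types grouped together agree on the relevant valuation. Every failed test splits the group, so only a few scales can fail.

The characterization also shows where finiteness matters. Sharing reduces to strict incentive compatibility when agents can exchange money, or when they have private values and never share the same preferences. When interests can coincide, it imposes further inequalities, even in a vote between two outcomes. The weak form of sharing describes the functions that finite mechanisms can approximate, and these form a polytope.

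Section~\ref{sec:lit} reviews earlier work, and Section~\ref{sec:model} presents the model and two examples. Section~\ref{sec:main} states the characterization and proves necessity. Section~\ref{sec:mechanism} builds the mechanism. Section~\ref{sec:classes} simplifies the conditions in standard environments, and Section~\ref{sec:approx} treats approximation.

\section{Related Literature}\label{sec:lit}

\citet{BMT} study rationalizable implementation under complete information and introduce Maskin monotonicity$^*$. \citet{Xiong} and \citet{JKL} give complete characterizations in that setting. Under incomplete information, \citet{BM08} and \citet{OT} introduce interim rationalizable monotonicity. \citet{KSS} show that a weaker condition is necessary and almost sufficient, and \citet{JLP} characterize implementation in ICR together with its refinements. These sufficiency results use infinite mechanisms. Finite mechanisms have a special role in \citet{OT}: with small message costs, continuous implementation by a finite mechanism is equivalent to rationalizable implementation by a finite mechanism.

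The closest result is that of \citet{CKSX}. Under complete information and with transfers, they show that Maskin monotonicity$^*$ characterizes exact implementation by finite mechanisms. Corollary~\ref{cor:complete} gives the corresponding statement when transfers are replaced by a single bad outcome.

Our mechanism borrows two ideas from \citet{AMa,AMb}: dividing a report into many small portions that are corrected in sequence, and eliciting information through lotteries of rapidly decreasing weight. Their implementation is approximate, and their incomplete-information result assumes that agents can be punished individually. The pools in our monotonicity condition adapt their measurability condition and the inseparability of \citet{BM09}. Using a challenge to trigger elicitation only off the intended path follows \citet{CKSX}. \citet{KS} show that assumptions resembling quasi-linearity cannot simply be dropped from these results: when preferences are identical, a further condition, restricted deception-proofness, is necessary. Our first example uses the same common-interest reasoning. Sharing is necessary for all preferences and, with monotonicity, is also sufficient.

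On the information side, \citet{MOT} use sequential obedience to describe the limits of what information design can implement in binary-action supermodular games. Weak sharing plays a similar part for mechanisms. Like \citet{GV}, we extract a direct representation from the ICR hierarchy. We do not use their results, and we do not study the set of outcomes of a fixed game.

\section{Model}\label{sec:model}

\paragraph{Environments}
An \emph{environment} consists of agents $i=1,\dots,n$, finite type sets $T_i$, beliefs $\pi_i(\cdot\mid t_i)\in\Delta(T_{-i})$, a finite outcome set $X$ with $|X|\geq2$, and expected-utility preferences. Let $V=\{v\in\reals^X:\sum_xv_x=0\}$. At the type profile $t$, agent $i$ assigns utility $\langle u_i(t),z\rangle$ to $z\in\reals^X$, where without loss $u_i(t)\in V$. Beliefs need not come from a common prior.

A \emph{social choice function} is a map $f\colon T\to\Delta(X)$. Types $t_i$ and $t_i'$ belong to the same \emph{cell} if $f(t_i,\cdot)=f(t_i',\cdot)$. Write $C_i$ for the set of cells and $[t_i]$ for the cell of $t_i$. We regard $f$ as a function on $C=\prod_iC_i$.

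\paragraph{Valuations}
An \emph{availability system} $Y$ specifies, for each agent $j$, a finite set $Y_j$ and a nonempty set $Y_j(t_j)\subseteq Y_j$ of elements available to each type. A conjecture of agent $i$ assigns to every $t_{-i}$ a distribution $\lambda(\cdot\mid t_{-i})$ on $\prod_{j\neq i}Y_j(t_j)$. For type $t_i$, it induces the \emph{valuation} $p\colon Y_{-i}\to V$ given by
\[
p(y)=\sum_{t_{-i}}\pi_i(t_{-i}\mid t_i)\,\lambda(y\mid t_{-i})\,u_i(t_i,t_{-i}).
\]
The expected utility of an \emph{act} $h\colon Y_{-i}\to\reals^X$ is $p\cdot h=\sum_y\langle p(y),h(y)\rangle$. Let $P(t_i;Y)$ be the polytope of these valuations. It grows when more elements are available.

Suppose a possibly random map $\phi$ from $Y_{-i}$ to $Y'_{-i}$ sends profiles available to $t_{-i}$ to profiles available to $t_{-i}$, for every $t_{-i}$. The \emph{image} of $p$ is $p'(y')=\sum_y\phi(y'\mid y)p(y)$. This operation does not depend on $t_i$, and it maps $P(t_i;Y)$ into $P(t_i;Y')$.

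The \emph{truthful valuation} $p^*(t_i)$ is obtained when $Y_j=C_j$ and only $[t_j]$ is available to $t_j$. We rescale each type's utility so that $\|p^*(t_i)\|_1\in\{0,1\}$. The function $f$ is \emph{strictly incentive compatible} if
\begin{equation}\label{IC}
p^*(t_i)\cdot\bigl(f([t_i],\cdot)-f(c,\cdot)\bigr)>0
\quad\text{for all $i$, $t_i$, and $c\in C_i\setminus\{[t_i]\}$.}
\end{equation}

\paragraph{Interim Correlated Rationalizability}
A \emph{finite mechanism} consists of finite message sets $M_i$ and a map $g\colon M\to\Delta(X)$, extended to independent mixed messages. A best response to a valuation $p$ is a message that maximizes $p\cdot g(m_i,\cdot)$. Let $\R_i^0(t_i)=M_i$, and let $\R_i^{r+1}(t_i)$ be the set of best responses to valuations in $P(t_i;\R^r)$. These sets decrease and reach a nonempty limit $\R_i(t_i)$ after finitely many rounds. The limit is the set of best responses to valuations in $P(t_i;\R)$, and it contains every family of sets whose elements are best responses to valuations on that family.

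\begin{definition}[Finite implementation]
A mechanism \emph{implements} $f$ if $g(m)=f(t)$ for every $t\in T$ and every $m\in\prod_i\R_i(t_i)$. The function $f$ is \emph{finitely implementable} if some finite mechanism implements it.
\end{definition}

We use the minimax theorem in the following form \citep[cf.][]{Pearce}. Suppose a mixed message $\sigma$ is a best response to no valuation in a nonempty polytope $P$, and $A\subseteq M_i$ contains a best response to each of them. Then some $\sigma'\in\Delta(A)$ is strictly better than $\sigma$ for every $p\in P$.

\begin{lemma}[Rationalizable sets of an implementing mechanism]\label{lem:cells}
Suppose that a finite mechanism implements $f$. Every $m_i\in\R_i(t_i)$ is a best response to every $p\in P(t_i;\R)$. Types in the same cell have the same rationalizable set, and types in different cells have disjoint ones.
\end{lemma}

\begin{proof}
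Against $m_{-i}\in\R_{-i}(t_{-i})$, every message in $\R_i(t_i)$ yields $f(t_i,t_{-i})$. Hence one message cannot serve two cells. Moreover, all rationalizable messages of types in one cell yield the same outcomes against rationalizable opponents. Each $p\in P(t_i;\R)$ has a best response in $\R_i(t_i)$, so all these messages are best responses to $p$ and belong to $\R_i(t_i)$.
\end{proof}

\subsection{Examples}

\paragraph{Example 1: An Obstruction in a Two-Person Vote.}
Two agents vote on a reform. Independently and with equal probabilities, each is a supporter $(+)$, who maximizes the probability of reform, or an opponent $(-)$, who minimizes it. Identify a lottery with this probability, and let
\[
f(+,+)=x,\qquad f(+,-)=f(-,+)=y,\qquad f(-,-)=z,
\]
where $x,y,z\in(0,1)$ and $x>z$. This function is strictly incentive compatible.

Suppose that a finite mechanism implements $f$. Fix $m_i^-\in\R_i(-)$, and let $(m_1,m_2)$ maximize
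\[
g(m_1,m_2)+g(m_1,m_2^-)+g(m_1^-,m_2).
\]
Then $m_i$ is a supporter's best response when the other agent plays $m_j$ as a supporter and $m_j^-$ as an opponent. Both messages are therefore rationalizable for supporters, and the maximum equals $x+2y$. The profile $(m_1^-,m_2^-)$ attains $3z$, so $x+2y\geq3z$. This inequality fails at $(x,y,z)=(\frac34,\frac14,\frac12)$.

\paragraph{Example 2: Failure of the Direct Mechanism.}
Now let $(x,y,z)=(\frac34,\frac7{16},\frac12)$. In the direct mechanism, a supporter wants to match the other agent's report and an opponent wants to differ from it. No report is ever eliminated. We will see that this function is nevertheless finitely implementable.

\section{Direct Representation of Finite Mechanisms}\label{sec:main}

\subsection{Monotonicity}

A \emph{role} of agent $j$ is either a \emph{claim} $c\in C_j$ or a subset of $T_j$. Let $\Lambda_j$ be the disjoint union of these two sets. A subset stands for a message that all its members may send.

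A \emph{deception} $D=(\beta,\mathcal K)$ specifies sets of claims $\beta_j(t_j)\ni[t_j]$ and families $\mathcal K_j$ of nonempty subsets of $T_j$, called \emph{pools}. It is an availability system on roles: the claims in $\beta_j(t_j)$ and the pools containing $t_j$ are available to $t_j$. A \emph{lie} of $D$ is a pair $(t_i,a)$ with $a\in\beta_i(t_i)\setminus\{[t_i]\}$. The deception is \emph{truthful} if it has no lie and each pool lies within a cell.

A nonempty set $S\subseteq T_i$ is \emph{sustained} under $D$ if some ray $\reals_+e$, with $e\neq0$, meets $P(t_i;D)$ for every $t_i\in S$. The ray includes the origin. A lie $(t_i,a)$ is \emph{refuted} under $D$ if there is an act $d\colon\Lambda_{-i}\to V$ such that
\begin{enumerate}[label=(R\arabic*)]
\item $p\cdot d>0$ for every $p\in P(t_i;D)$;
\item $p^*(t_i')\cdot d\leq0$ for every $t_i'\in a$, where $d$ is restricted to $C_{-i}$;
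\item $f(a,c_{-i})+d(c_{-i})\in\Delta(X)$ for every $c_{-i}\in C_{-i}$.
\end{enumerate}
Thus $d$ is a feasible change in outcomes that attracts the liar and does not attract those for whom the claim is true.

\begin{definition}[Monotonicity]
A deception is \emph{stable} if all its pools are sustained and none of its lies is refuted. The function $f$ is \emph{monotone} if every stable deception is truthful.
\end{definition}

The condition can be checked by iterated deletion. Let $D^1$ contain all claims and all nonempty pools. Obtain $D^{q+1}$ from $D^q$ by deleting the lies refuted and the pools not sustained under $D^q$. Fix $Q\geq1$ such that $D^{Q+1}$ is stable. Smaller deceptions sustain fewer sets and refute more lies, so every stable deception is contained in every $D^q$. Hence $f$ is monotone if and only if $D^{Q+1}$ is truthful. For the same reason, every set sustained under $D^q$ is a pool of $D^{q+1}$.

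\subsection{Sharing}

A \emph{position} of agent $j$ is either a cell, in which case she is \emph{honest}, or a pair $(S,c)$, in which case she \emph{lies}. Here the \emph{class} $S$ is a nonempty subset of a cell $[S]$, and $c\neq[S]$ is a claim. The positions available to $t_j$ are $[t_j]$ and the pairs $(S,c)$ with $t_j\in S$. Call this system $\Xi$. For a profile of positions $\xi$, let $\tr(\xi)$ be the profile of true cells and $\cl(\xi)$ the profile of claims. An honest agent claims her true cell.

\begin{definition}[Sharing]
The function $f$ satisfies \emph{sharing} if there are shares $\delta_i(\xi)\in V$, equal to zero when $i$ is honest in $\xi$, such that
\begin{equation}\label{S1}
\sum_i\delta_i(\xi)=f(\tr(\xi))-f(\cl(\xi))\quad\text{for every }\xi,
\end{equation}
and, for every agent $i$ and every lying position $(S,c)$,
\begin{equation}\label{S2}
p\cdot\delta_i\bigl((S,c),\cdot\bigr)>0\quad\text{for every }p\in\bigcap_{t_i\in S}P(t_i;\Xi).
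\end{equation}
\end{definition}

Shares are differences of outcomes and need not be feasible on their own. Taking a singleton class and honest opponents shows that sharing implies \eqref{IC}.

Call $f$ \emph{responsive} if all cells are singletons. A profile of positions is then a pair $(t,c)$ of true and reported type profiles. The shares sum to $f(t)-f(c)$, and \eqref{S2} becomes
\begin{equation}\label{S3}
\sum_{t_{-i}}\pi_i(t_{-i}\mid t_i)\min_{c_{-i}}\bigl\langle u_i(t),\delta_i(t,c)\bigr\rangle>0
\quad\text{whenever }c_i\neq t_i.
\end{equation}

\subsection{The Characterization}

\begin{theorem}[Direct Representation of Finite Mechanisms]\label{thm:main}
For every environment and every social choice function $f$, the following conditions are equivalent:
\begin{enumerate}
\item $f$ is finitely implementable;
\item there is a finite mechanism with $C_i\subseteq M_i$, $g=f$ on $C$, and $\R_i(t_i)=\{[t_i]\}$ for all $i$ and $t_i$;
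\item $f$ is monotone and satisfies sharing.
\end{enumerate}
\end{theorem}

The implication $(2)\Rightarrow(1)$ is immediate, and Section~\ref{sec:mechanism} proves $(3)\Rightarrow(2)$.

\begin{proof}[Proof of $(1)\Rightarrow(3)$]
Fix an implementing mechanism. By Lemma~\ref{lem:cells}, we can choose for each cell $c$ a message $m_i^c$ that is rationalizable exactly for the types in $c$. For $S\subseteq T_i$, write $\R_i^r(S)=\bigcap_{t_i\in S}\R_i^r(t_i)$.

\emph{Monotonicity.} Let $D$ be stable. We show by induction on $r$ that $m_i^a\in\R_i^r(t_i)$ for every $a\in\beta_i(t_i)$, and that $\R_i^r(S)\neq\varnothing$ for every pool $S$. Both statements hold at $r=0$. Given them at $r$, map each claim $c$ to $m_j^c$, each pool $S$ to an element of $\R_j^r(S)$, and all other roles arbitrarily. This map $\chi$ sends $P(t_i;D)$ into $P(t_i;\R^r)$.

If $S$ is sustained by the ray $\reals_+e$, a message maximizing $e\cdot g(m_i,\chi(\cdot))$ belongs to $\R_i^{r+1}(S)$. Suppose that $m_i^a\notin\R_i^{r+1}(t_i)$ for some $a\in\beta_i(t_i)$. Then $a\neq[t_i]$. By the minimax theorem, there is a mixed message $\sigma$ for which
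\[
d=g(\sigma,\chi(\cdot))-g(m_i^a,\chi(\cdot))
\]
satisfies (R1). It satisfies (R3) by construction and (R2) by Lemma~\ref{lem:cells}. This contradicts stability and completes the induction. Since different cells have disjoint rationalizable sets, $D$ is truthful.

\emph{Sharing.} We attach a sequence of mixed messages $(\sigma^r)_{r\geq0}$ to every position. For an honest position $c$, it is constant at $m_i^c$. For a lying position $(S,c)$, it starts at $\sigma^0=m_i^c$. Let $P^r=\bigcap_{t_i\in S}P(t_i;\R^r)$.
\begin{itemize}
\item If $\sigma^r$ is supported on $\R_i^{r+1}(S)$, let $\sigma^{r+1}=\sigma^r$.
\item Otherwise $\sigma^r$ is a best response to no $p\in P^r$, while every best response to such a $p$ belongs to $\R_i^{r+1}(S)$. Choose $\sigma^{r+1}$ supported on $\R_i^{r+1}(S)$ and strictly better than $\sigma^r$ for every $p\in P^r$. If $P^r$ is empty, take $m_i^{[S]}$.
\end{itemize}
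Let $\bar r$ be a round at which the ICR iteration has reached its limit. The second case occurs at some $r<\bar r$, because $m_i^c$ is not rationalizable for $S$.

Given $\xi$, let $\sigma_j^r$ be the sequence attached to $\xi_j$, and define
\[
\delta_i(\xi)=\sum_{r<\bar r}\Bigl(g\bigl(\sigma^{r+1}_{<i},\sigma_i^{r+1},\sigma^r_{>i}\bigr)-g\bigl(\sigma^{r+1}_{<i},\sigma_i^r,\sigma^r_{>i}\bigr)\Bigr).
\]
Honest agents receive zero. The sum over $i$ telescopes to $g(\sigma^{\bar r})-g(\sigma^0)$, which gives \eqref{S1}. Now take $p\in\bigcap_{t_i\in S}P(t_i;\Xi)$. Its image under $\xi_{-i}\mapsto(\sigma_{<i}^{r+1},\sigma_{>i}^r)$ belongs to $P^r$. Every term of $\delta_i((S,c),\cdot)$ therefore has nonnegative value under $p$, and at least one has positive value. This is \eqref{S2}.
\end{proof}

\begin{corollary}[Decidability]
For rational data, there is an algorithm that decides whether $f$ is finitely implementable.
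\end{corollary}

\begin{proof}
Conditions (R1) and \eqref{S2} need only be checked at the vertices of the relevant polytopes. Refutation and sharing are thus finite systems of weak and strict linear inequalities. A set $S$ is sustained if and only if the polyhedra $\{\alpha p:\alpha\geq1,\ p\in P(t_i;D)\}$ have a common point, where $t_i$ ranges over the members of $S$ with $0\notin P(t_i;D)$. The deletion procedure ends after finitely many such tests.
\end{proof}

\paragraph{Examples continued.}
In the vote, the set $\{+,-\}$ is never sustained, and every lie is refuted by a small constant change in the probability of reform. Hence $f$ is monotone. If a supporter and an opponent both lie, large shares of opposite signs satisfy both. If two supporters lie, their shares sum to $x-z$, and \eqref{S3} requires each to exceed $z-y$. If two opponents lie, the utilities of their shares sum to $x-z$, and each must exceed $y-x$. Therefore $f$ is finitely implementable if and only if
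\[
|2y-x-z|<2(x-z).
\]
This holds in Example~2 and fails in Example~1.

\section{The Implementing Mechanism}\label{sec:mechanism}

Throughout this section, $f$ is monotone and $\delta$ satisfies \eqref{S1} and \eqref{S2}. Let $\kappa>0$ be a lower bound on the left side of \eqref{IC}.

\subsection{Refutations and Probes}

Every lie $\ell=(t_i,a)$ of $D^1$ is refuted under $D^{q}$ and deleted at some \emph{date} $q=q(\ell)\leq Q$. Let $d^\ell$ refute it at that date. We may assume that the inequalities in (R2) are strict and that the lotteries in (R3) have full support. To arrange this, mix the lotteries in (R3) with a small weight on $f([t_i],\cdot)$ and a much smaller weight on the uniform lottery. Strictness follows from \eqref{IC}, and (R1) is preserved by compactness.

A \emph{probe} of agent $i$ is a $V$-valued act of Euclidean norm one, defined on her opponents' roles or on their positions. Given a tolerance $\theta>0$, a probe $e$ \emph{fits} a valuation $p$ if $p$ is within distance $\theta$ of $\reals_+e$. Let $T_i(e;Y)$ be the set of types $t_i$ such that $e$ fits some element of $P(t_i;Y)$.

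\begin{lemma}[Probes]\label{lem:probes}
There are $\gamma,\theta,\theta'>0$ and finite menus of probes with the following properties.
\begin{enumerate}[label=(\roman*)]
\item If a probe is within $\theta'$ of maximizing $p\cdot e$ over its menu, it fits the valuation $p$.
\item For $q\leq Q$, the set $T_i(e;D^q)$ is empty or is a pool of $D^{q+1}$.
\item Let $(S,c)$ be a lying position with $S\subseteq T_i(e;\Xi)$. If $e$ fits $p$, and $p\in P(t_i;\Xi)$ for some $t_i\in S$, then $p\cdot\delta_i((S,c),\cdot)\geq\gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $2\gamma>0$ be a lower bound on the left side of \eqref{S2}. We first show that (ii) and (iii) hold for all probes when $\theta$ is small. Otherwise, take counterexamples with $\theta\to0$. Pass to a subsequence along which the finite data are constant and the probes and valuations converge.

In (ii), the limit shows that the set is sustained under $D^q$, so it is a pool of $D^{q+1}$. In (iii), the limit $p$ and valuations $p_{t_i'}\in P(t_i';\Xi)$, for $t_i'\in S$, lie on one ray. Their images under $\tr$ are truthful valuations, which are nonzero by \eqref{IC} and hence have the same norm. All these valuations therefore coincide, and \eqref{S2} gives the value at least $2\gamma$. Both conclusions are contradictions.

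For (i), let each menu be a $\theta'$-net of the unit sphere. Valuations have Euclidean norm at most $U=\max_{i,t}|u_i(t)|$. A probe as in (i) satisfies $p\cdot e\geq|p|-(1+U)\theta'$. Hence $\bigl|p-|p|e\bigr|^2\leq2U(1+U)\theta'$, which is at most $\theta^2$ for small $\theta'$.
\end{proof}

Let $\bar\delta$ bound $|p\cdot\delta_i(\xi_i,\cdot)|$ over all valuations and positions. Fix an integer $J>\max_i|T_i|$ such that
\begin{equation}\label{J}
(J-|T_i|)\gamma-|T_i|\bar\delta\geq J\gamma/2\quad\text{for every }i.
\end{equation}
We next choose $\eta>0$ small, and then $\varepsilon>0$ small given $\eta$, with $1/\varepsilon$ an integer. The constants in $O(\cdot)$ depend on neither. Put
\[
\zeta=\varepsilon^{2Q+2},\qquad L=\zeta^{-4J},\qquad W_l=\zeta^{4l}L\quad(l=1,\dots,J).
\]
Divide the \emph{slots} $1,\dots,L$ into $1/\zeta$ consecutive \emph{blocks} of equal size. Let $B_s$ be the block of slot $s$.

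\subsection{Messages and Outcomes}

A \emph{plain} message of agent $i$ is a claim $a\in C_i$. A \emph{flagged} message consists of
\begin{itemize}
\item a lie $\ell$ of agent $i$, whose claim we denote by $a$;
\item a probe $e^q$ on roles for each $q=q(\ell),\dots,Q$;
\item a \emph{list} $b$, which assigns a claim to each block, and a \emph{counter} $k\in\{0,\dots,L\}$;
\item a probe $e^{l,B}$ on positions for each \emph{level} $l\leq J$ and each block $B$.
\end{itemize}
All probes are taken from the menus. In both cases we call $a$ the \emph{anchor}. An agent with a single cell has only one message.

A flagged message determines the following objects. Its role at date $q\leq Q+1$ is
\[
\rho^q=a\quad\text{if }q\leq q(\ell),
\qquad
\rho^q=T_i(e^{q-1};D^{q-1})\quad\text{if }q>q(\ell).
\]
Its \emph{target} $\tau$ is the cell containing $\rho^{Q+1}$. This cell exists by Lemma~\ref{lem:probes}(ii) and monotonicity. If $\rho^{Q+1}$ is empty, use a fixed cell. Its classes are $S^1=\tau$ and
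\begin{equation}\label{classes}
S^{l+1}=S^l\cap\bigcap_BT_i(e^{l,B};\Xi),
\end{equation}
except that $S^{l+1}=S^l$ if this intersection is empty. For a plain message, all roles, the target, all classes, and all entries of the list equal $a$, and $k=L$.

The \emph{current claim} of agent $j$ in slot $s$ is $c_j(s)=\tau_j$ if $s\leq k_j$, and $c_j(s)=b_j(B_s)$ otherwise. Raising the counter thus replaces the list by the target, one slot at a time. For an integer $\nu$, define the position
\[
\xi_j^l(B,\nu)=
\begin{cases}
(S_j^l,b_j(B))&\text{if }b_j(B)\neq\tau_j\text{ and }k_j<\nu,\\
\tau_j&\text{otherwise.}
\end{cases}
\]

Let $F_0=\frac1L\sum_sf(c(s))$. Let $F_\eta$ be the expectation of this lottery when each agent's claim is replaced by her anchor, independently with probability $\eta$. Write $\mathbb E_l$ for the average over $w\in\{1,\dots,W_l\}$, write $q_i=q(\ell_i)$, and fix for every cell $\tau_i$ of a flagged agent a different cell $\tau_i'$. Define
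\begin{align*}
H&=\sum_{i\text{ flagged}}\Bigl(\varepsilon^{2q_i}d^{\ell_i}(\rho_{-i}^{q_i})+\sum_{q=q_i}^Q\varepsilon^{2q+1}e_i^q(\rho_{-i}^q)\Bigr),\\
A&=\zeta\sum_{i\text{ flagged}}\frac{k_i}L\bigl(f(\tau)-f(\tau_i',\tau_{-i})\bigr),\\
\Phi^l&=f(\tau)-\frac1L\sum_i\sum_{s>k_i}\mathbb E_l\,\delta_i\bigl(\xi^l(B_s,s+w)\bigr),\\
G^l&=\zeta^{4l+3}\sum_{i\text{ flagged}}\sum_B\mathbb E_l\,e_i^{l,B}\bigl(\xi^l_{-i}(B,k_i+1+w)\bigr).
\end{align*}
The outcome function is
\begin{equation}\label{g}
g=F_\eta+H+A+\sum_{l=1}^J\Bigl(\frac{\Phi^l-F_0}J+G^l\Bigr).
\end{equation}
The term $H$ rewards refutations and elicits targets. The term $A$ is a small reward for raising the counter. The term $\Phi^l$ pays shares at level $l$, and $G^l$ elicits the valuation of those shares.

\begin{lemma}[Properties of the outcome function]\label{lem:g}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item $\Phi^l-F_0=O(\zeta^{4l})$ and $G^l=O(\zeta^{4l+2})$. Hence $g=F_\eta+H+O(\zeta)$.
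\item For small $\varepsilon$, $g(m)$ is a lottery. It equals $f(m)$ when all messages are plain.
\item Suppose that $k_i<L$ and $k_j\geq k_i$ for all $j$. Raising $k_i$ by one changes $\Phi^l$ by
$\frac1L\mathbb E_l\,\delta_i\bigl(\xi^l(B_{k_i+1},k_i+1+w)\bigr)$
and changes $G^l$ by $O(\zeta^2/L)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Fix $w$ and a slot $s$ such that no counter lies in $[s,s+w)$. Then $\xi^l(B_s,s+w)$ has claims $c(s)$ and true cells $\tau$, and every agent with $k_i\geq s$ is honest in it. By \eqref{S1},
\[
f(\tau)-\sum_{i:k_i<s}\delta_i\bigl(\xi^l(B_s,s+w)\bigr)=f(c(s)).
\]
There are at most $nW_l=n\zeta^{4l}L$ other slots. The bound on $G^l$ holds because there are $1/\zeta$ blocks.

(ii) Every term added to $F_\eta$ in \eqref{g} lies in $V$, and all vanish at plain profiles. Otherwise, let $q$ be the earliest date of a flag. All roles at date $q$ are anchors, so
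\[
g=F_\eta+\varepsilon^{2q}\sum_{i:q_i=q}\bigl(y_i-f(a)\bigr)+O(\varepsilon^{2q+1}),
\]
where $a$ is the anchor profile and the $y_i$ are the full-support lotteries of (R3). Coordinatewise, $F_\eta\geq\eta^nf(a)$. Hence $g\geq0$ when $n\varepsilon^2\leq\eta^n$ and $\varepsilon$ is small.

(iii) For a given $w$, the position $\xi_i^l(B_s,s+w)$ changes only at the slot $s=k_i+1-w\leq k_i$. This slot contributes no term to $\Phi^l$, because every counter is at least $k_i$. The only effect is therefore the removal of agent $i$'s term for slot $k_i+1$. In $G^l$, each comparison between two counters changes for at most one value of $w$. The change is $O(\zeta^{4l+3}\zeta^{-1}/W_l)=O(\zeta^2/L)$.
\end{proof}

\subsection{Rationalizable Messages}

\begin{proof}[Proof of $(3)\Rightarrow(2)$ in Theorem~\ref{thm:main}]
In each step, $m_i\in\R_i(t_i)$ is a best response to some $p\in P(t_i;\R)$, and gains are evaluated with $p$.

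\medskip\noindent\textbf{Step 1: Targets are true.}
We show by induction on $q$ that the role $\rho^q$ of every rationalizable message is available to its sender under $D^q$. This holds at $q=1$. Suppose it holds at $q\leq Q$. The image $p^q$ of $p$ under $m_{-i}\mapsto\rho_{-i}^q$ then belongs to $P(t_i;D^q)$.

The two deviations below keep the anchor but may change the target. We accompany them by setting the counter to zero and choosing a list that reproduces the old current claims outside one block. By Lemma~\ref{lem:g}(i), $g-H$ then changes by $O(\zeta)$.

Suppose first that $m_i$ is plain or has $q_i>q$. Its roles at dates $q$ and $q+1$ are its anchor $a$, which is available under $D^q$. If the lie $\ell=(t_i,a)$ is deleted at date $q$, let the agent switch to a message flagged with $\ell$. Her roles up to date $q$ are unchanged. She gains
\[
\varepsilon^{2q}\,p^q\cdot d^\ell+O(\varepsilon^{2q+1}),
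\]
which is positive by (R1). Hence $a$ remains available under $D^{q+1}$.

Suppose next that $q_i\leq q$. Changing $e_i^q$ affects her own term of weight $\varepsilon^{2q+1}$ and her role at date $q+1$. That role enters $H$ only with weights at most $\varepsilon^{2q+2}$. Hence $e_i^q$ maximizes $p^q\cdot e$ over the menu up to $O(\varepsilon)$. By Lemma~\ref{lem:probes}(i) and (ii), $\rho_i^{q+1}$ contains $t_i$ and is a pool of $D^{q+1}$.

This completes the induction. Since $D^{Q+1}$ is truthful, every rationalizable message of $t_i$ has target $[t_i]$.

\medskip\noindent\textbf{Step 2: Classes contain the true type.}
We show by induction that $t_i\in S_i^l$ for every rationalizable message of every type $t_i$. Step~1 gives the case $l=1$, and it settles plain messages. Assume the claim at level $l\leq J$, and let $m_i$ be flagged. Let $p^{l,B}$ be the image of $p$ under the random map
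\[
m_{-i}\mapsto\xi^l_{-i}(B,k_i+1+w),\qquad w\text{ uniform on }\{1,\dots,W_l\}.
\]
By the induction hypothesis, $p^{l,B}\in P(t_i;\Xi)$.

The probe $e_i^{l,B}$ earns $\zeta^{4l+3}\,p^{l,B}\cdot e_i^{l,B}$. It otherwise affects only her classes at levels above $l$, whose effect on $g$ is $O(\zeta^{4l+4})$ by Lemma~\ref{lem:g}(i). It is therefore optimal in its menu up to $O(\zeta)$, and it fits $p^{l,B}$. Hence $t_i$ belongs to the intersection in \eqref{classes}, and that intersection is $S_i^{l+1}$.

\medskip\noindent\textbf{Step 3: All counters equal $L$.}
Let $k$ be the smallest counter in any rationalizable message of any type. Suppose that $k<L$ and that $m_i$ attains it. Consider raising her counter by one, and let $B=B_{k+1}$. Lemma~\ref{lem:g}(iii) applies against all rationalizable opponents. The term $H$ is unchanged. By Step~1 and \eqref{IC}, the gain from $A$ is at least $\zeta\kappa/L$. The terms $G^l$ cost $O(\zeta^2/L)$. The net gain from these terms is positive.

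If $b_i(B)=\tau_i$, then $F_\eta$, $F_0$, and every $\Phi^l$ are unchanged, so the deviation is profitable.

If $b_i(B)\neq\tau_i$, one current claim changes, and $F_\eta-F_0$ changes by $O(\eta/L)$. The gain from $\Phi^l$ is
\[
\frac1L\;p^{l,B}\cdot\delta_i\bigl((S_i^l,b_i(B)),\cdot\bigr).
\]
The classes decrease, so $S_i^{l+1}=S_i^l$ at all but at most $|T_i|$ levels. At such a level, $S_i^l\subseteq T_i(e_i^{l,B};\Xi)$, and $e_i^{l,B}$ fits $p^{l,B}$ by Step~2. Lemma~\ref{lem:probes}(iii) then bounds the gain below by $\gamma/L$. By \eqref{J}, the gain from $\frac1J\sum_l\Phi^l$ is at least $\gamma/(2L)$. For small $\eta$, the deviation is again profitable. Hence $k=L$, and all current claims are true.

\medskip\noindent\textbf{Step 4: Anchors are true.}
Suppose that $m_i$ has anchor $a\neq[t_i]$. Switching to the plain message $[t_i]$ leaves her current claims unchanged and corrects her anchor. In $F_\eta$, the opponents' claims are all true with probability at least $1-n\eta$. The gain from $F_\eta$ is thus at least $\eta(\kappa-O(\eta))$. All other terms of $g$ are $O(\varepsilon^2)$, so the deviation is profitable.

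\medskip\noindent\textbf{Step 5: No flag is rationalizable.}
Otherwise, let $q$ be the earliest date of a flag in any rationalizable message, and let $m_i$ carry such a flag $\ell$. By Step~4, its anchor is $[t_i]$, and the opponents' roles at date $q$ are their true cells. Switching to the plain message $[t_i]$ changes neither $F_\eta$ nor her roles up to date $q$. She gains
\[
-\varepsilon^{2q}\,p^*(t_i)\cdot d^\ell+O(\varepsilon^{2q+1}),
\]
which is positive because (R2) holds strictly.

Every rationalizable message of $t_i$ is therefore plain and true. Since $\R_i(t_i)$ is nonempty, it equals $\{[t_i]\}$.
\end{proof}

\section{Standard Environments}\label{sec:classes}

Pools and shares address separate obstacles, and each disappears in familiar settings. Proofs for this section are in the Appendix.

Call $f$ \emph{claim monotone} if every deception that has a lie and no pools has a refuted lie. Together with \eqref{IC}, this is interim rationalizable monotonicity, written on cells. Values are \emph{private} if $u_i(t)$ depends only on $t_i$. Types are \emph{diverse} if, for each agent, the vectors $\bar u_i(t_i)=\sum_{t_{-i}}\pi_i(t_{-i}\mid t_i)u_i(t)$ are nonzero and no two are positive multiples of each other.

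\begin{proposition}[Dispensing with pools]\label{prop:pools}
Suppose that types are diverse or that values are private. A strictly incentive compatible function is monotone if and only if it is claim monotone.
\end{proposition}

\begin{proposition}[Dispensing with shares]\label{prop:shares}
Sharing is equivalent to strict incentive compatibility in each of the following cases.
\begin{enumerate}[label=(\roman*)]
\item For all $i\neq j$, some $v\in V$ satisfies $\langle u_i(t),v\rangle>0>\langle u_j(t),v\rangle$ for every $t$.
\item Values are private or $f$ is responsive, and at every $t$ the vectors $u_1(t),\dots,u_n(t)$ are nonzero and no two are positive multiples of each other.
\end{enumerate}
\end{proposition}

Case (i) holds when the designer can move money between agents. When $|X|\geq3$, type diversity and the condition on utilities in (ii) are generic. The two propositions and Theorem~\ref{thm:main} thus give the following statement.

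\begin{corollary}[Generic environments]\label{cor:generic}
Let $|X|\geq3$ and fix the beliefs. For generic private values, a function is finitely implementable if and only if it is strictly incentive compatible and claim monotone. For generic interdependent values, the same holds for responsive functions.
\end{corollary}

Under complete information, the usual definition of implementation constrains outcomes only at the true states. Theorem~\ref{thm:main} can be applied after extending the function to disagreeing reports.

\begin{corollary}[Complete information]\label{cor:complete}
Let $n\geq2$, let $\Omega$ be a finite set of commonly known states, and let $\varphi\colon\Omega\to\Delta(X)$. Suppose that some lottery $z^0$ is strictly worse than $\varphi(\omega)$ for every agent at every state $\omega$. A finite mechanism yields $\varphi(\omega)$ at every rationalizable profile of every state $\omega$ if and only if $\Omega$ has a partition, with $\varphi$ constant on its elements, such that for every element $E$ and every $\omega\notin E$:
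\begin{enumerate}[label=(\roman*)]
\item some agent strictly prefers some lottery $y$ to $\varphi(E)$ at $\omega$, and weakly prefers $\varphi(E)$ to $y$ at every state in $E$;
\item if all agents have the same preferences over lotteries at $\omega$, they strictly prefer $\varphi(\omega)$ to $\varphi(E)$ at $\omega$.
\end{enumerate}
\end{corollary}

Condition (i) is Maskin monotonicity$^*$. With transfers, large fines provide $z^0$ and (ii) is vacuous, which is the case studied by \citet{CKSX}.

\section{Approximate Implementation}\label{sec:approx}

Let $\mathcal F$ be the set of finitely implementable functions in a given environment. Its closure is the set of functions that finite mechanisms implement virtually.

The set $\mathcal F$ contains the constant functions and is convex. To see convexity, let agents send a message in each of two implementing mechanisms, and draw at random the one that is used. Each component of a best response is a best response to the corresponding marginal valuation. Each component of a rationalizable message is therefore rationalizable in its own mechanism.

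For all but finitely many $\lambda$, the cells of $(1-\lambda)f+\lambda f'$ form the common refinement of the cells of $f$ and $f'$. Hence some $f_0\in\mathcal F$ has cells $C^*$ that refine those of every member of $\mathcal F$. A function satisfies \emph{weak sharing} if it depends only on the cells $C^*$ and admits shares, defined with these cells, that satisfy \eqref{S1} and the weak form of \eqref{S2}.

\begin{theorem}[The implementable polytope]\label{thm:polytope}
In every environment, the closure of $\mathcal F$ is the set of functions that satisfy weak sharing. This set is a polytope.
\end{theorem}

\begin{proof}
Weak sharing is a finite system of weak linear inequalities in $(f,\delta)$. Its projection on $f$ is a bounded polyhedron $\mathcal W$. For any $f$ that depends only on $C^*$, let $f_\lambda=(1-\lambda)f+\lambda f_0$. It has cells $C^*$ for all small $\lambda>0$.

If $f\in\mathcal F$, then $f_\lambda\in\mathcal F$, and $f_\lambda\in\mathcal W$ by Theorem~\ref{thm:main}. Since $\mathcal W$ is closed, it contains $f$ and hence the closure of $\mathcal F$.

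Conversely, let $f\in\mathcal W$. Mixing its shares with those of $f_0$ shows that $f_\lambda$ satisfies sharing. Deceptions, valuations, and sustained sets depend only on the cells. If $d$ refutes a lie for $f_0$, then $\lambda d$ refutes it for $f_\lambda$. Every deception that is stable for $f_\lambda$ is thus stable for $f_0$, and so is truthful. By Theorem~\ref{thm:main}, $f_\lambda\in\mathcal F$, and $f_\lambda\to f$.
\end{proof}

The supremum of a linear objective over all finite implementing mechanisms is therefore the value of a linear program. If types are diverse, the cells $C^*$ are singletons. Indeed, adding a small multiple of $\sum_i\bar u_i(t_i)/|\bar u_i(t_i)|$ to the uniform lottery gives a responsive function for which truthful reporting is strictly dominant. Weak sharing is then the weak form of \eqref{S3}. In particular, the function of Example~1 cannot even be approximated, since it violates $x+2y\geq3z$.

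\section{Conclusion}\label{sec:conclusion}

For a fixed finite type space, the search over finite mechanisms reduces to two finite tests on the social choice function. Monotonicity determines whether lies can be exposed and the relevant types told apart. Sharing determines whether exposed lies can be withdrawn when several agents lie together. Table~\ref{tab} collects the results.

\begin{table}[htbp]
\centering\small
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{p{0.42\textwidth}p{0.48\textwidth}}
\hline
Setting & Necessary and sufficient conditions\\
\hline
Exact, any environment & Monotonicity and sharing\\
Exact, private values or diverse types & Claim monotonicity and sharing\\
Exact, with money & Monotonicity and strict incentive compatibility\\
Exact, generic private values, $|X|\geq3$ & Claim monotonicity and strict incentive compatibility\\
Approximate, any environment & Weak sharing\\
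\hline
\end{tabular}
\caption{Rationalizable implementation by finite mechanisms.}
\label{tab}
\end{table}

The mechanism uses lotteries and is very large, and we make no claim about the smallest one. We also require a single outcome at every type profile. If some profiles have zero probability under all beliefs, the theorem applies to any chosen extension of the function to those profiles. We have treated the weaker requirement that ignores them only in Corollary~\ref{cor:complete}. That requirement in general, and social choice correspondences, remain to be studied.

\appendix

\section{Proofs for Standard Environments}

\begin{proof}[Proof of Proposition~\ref{prop:pools}]
Monotonicity implies claim monotonicity by definition. Conversely, let $f$ be claim monotone and let $D=(\beta,\mathcal K)$ be stable. If $\beta$ has a lie, some act $d$ refutes a lie $(t_i,a)$ under $(\beta,\varnothing)$. In each case we extend $d$ from claims to pools and contradict stability.

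Suppose that types are diverse. Every valuation of $t_i$ sums to $\bar u_i(t_i)$, so sustained sets are singletons and lie within cells. Extend $d$ by treating the pool $\{t_j\}$ as the claim $[t_j]$. The extension refutes the lie under $D$. Hence $D$ is truthful.

Suppose that values are private. By \eqref{IC}, every type of an agent with several cells has nonzero utility. At role profiles that contain a pool, let $d$ be a large multiple of $u_i(t_i)$. This is better for $t_i$ than any value of $d$ on claims. Each conjecture under $D$ thus gives at least the gain of the conjecture obtained by replacing pools with true cells. The lie is again refuted under $D$, so $\beta$ has no lie.

It remains to place the pools within cells. Let $\beta_j'(t_j)$ consist of $[t_j]$ and the cells of all types that share a pool with $t_j$. Consider a lie $(t_i,[t_i'])$ of $\beta'$, where $t_i$ and $t_i'$ share a pool. The pool is sustained, so their utilities are positive multiples of each other, and they have conjectures that induce the same distribution of roles. Draw $t_{-i}$ and $t'_{-i}$ from their respective beliefs, independently conditional on the roles. For each $j$, the types $t_j$ and $t_j'$ then share a cell or a pool, so $[t_j']\in\beta_j'(t_j)$. Hence a positive multiple of $p^*(t_i')$ is a valuation of $t_i$ under $(\beta',\varnothing)$. Conditions (R1) and (R2) are then incompatible. No lie of $\beta'$ is refuted, so $\beta'$ has no lie.
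\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:shares}]
Assume \eqref{IC} and fix $\xi$. For a liar $i$ with claim $c_i$, let
\[
\Delta_i(\xi)=f(\tr(\xi))-f(c_i,\tr(\xi_{-i})).
\]
Call her \emph{constrained} if the intersection in \eqref{S2} is nonempty for her class. By \eqref{IC}, it suffices to give each constrained liar a share that she weakly prefers to $\Delta_i(\xi)$ at every type profile to which $\xi$ is available.

A sole liar receives $\Delta_i(\xi)$. If some liar is unconstrained, give every other liar $j$ the share $\Delta_j(\xi)$ and give her the remainder. Otherwise, choose two liars $i$ and $j$. There is a vector $v$ that is strictly good for $i$ and strictly bad for $j$ at all the relevant type profiles. In case (i), this is the hypothesis. In case (ii), $u_i$ and $u_j$ are constant on these profiles: either the profile is unique, or values are private and the types in a constrained class have the same utility. Take $v=u_i/|u_i|-u_j/|u_j|$. Give every other liar $j'$ the share $\Delta_{j'}(\xi)$. Divide the remainder $v_0$ into $v_0/2+Kv$ for $i$ and $v_0/2-Kv$ for $j$, with $K$ large.
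\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:complete}]
\emph{Necessity.} Let $\R(\omega)$ be the set of rationalizable profiles at $\omega$, and group states with the same set. As in Lemma~\ref{lem:cells}, every profile in $\R(\omega)$ is a Nash equilibrium at $\omega$.

Suppose that $\R(\omega')\subseteq\R(\omega)$. Against $\R_{-i}(\omega')$, all messages in $\R_i(\omega)$ yield the same outcome as those in $\R_i(\omega')$. They are therefore rationalizable at $\omega'$, and the two sets are equal.

Consequently, if $\omega\notin E$, some $m\in\R(E)$ is not a Nash equilibrium at $\omega$. A profitable deviation from $m$ gives (i). If preferences are identical at $\omega$, every maximizer of the common utility over $M$ is a Nash equilibrium and yields $\varphi(\omega)$. Since $m$ is not such a maximizer, (ii) follows.

\emph{Sufficiency.} We may assume that $z^0$ has full support. Let $T_i=\Omega$, with each type certain that the others have the same type. Values are then private. Put $f(t)=\varphi(E)$ if all $t_j$ lie in the same element $E$, and $f(t)=z^0$ otherwise. The cells are the elements of the partition, and \eqref{IC} holds.

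Consider a deception without pools in which $E\in\beta_j(\omega)$ for some $j$ and some $\omega\notin E$. If this holds for every $j$, take $i$ and $y$ from (i). Otherwise, take any $i$ for whom it holds, and let $y=\varphi(E)$. Let $d=y-\varphi(E)$ when all opponents claim $E$. At all other profiles, let $d$ be a small positive multiple of agent $i$'s utility vector at $\omega$. This act refutes the lie $(\omega,E)$ of agent $i$. By Proposition~\ref{prop:pools}, $f$ is monotone.

The shares in the preceding proof apply unless all liars in $\xi$ are constrained and have the same preferences. In that case, divide $f(\tr(\xi))-f(\cl(\xi))$ equally among them. Suppose that $\xi$ is available at state $\omega$. If the claims disagree, the total is $\varphi(\omega)-z^0$. If they agree, everyone lies, and the total is $\varphi(\omega)-\varphi(E)$ for some $E\not\ni\omega$. The total has positive utility in both cases, in the second by (ii). Hence sharing holds, and Theorem~\ref{thm:main} applies.
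\end{proof}

\end{document}
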